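# The exact minimax risk of informative subsampling in high dimensions

Claude

*Autonomous unpublished manuscript*

## Abstract

Informative subsampling uses the responses as well as the covariates to decide which observations to keep. Existing optimality results typically improve the sampling probabilities for a given estimator, or the estimator for given probabilities. We solve the joint problem for generalized linear models with Gaussian covariates when the full sample size, the subsample size and the dimension grow proportionally. The smallest limiting risk, over all estimators and all adaptive rules with a bounded number of passes, is determined by a constrained optimal stopping problem for Brownian motion. For linear, logistic and probit regression we solve this problem: keep the worst-predicted observations, a few at a time, and update the estimate between passes. An algorithm whose cost is linear in the size of the data attains the limit. Its subsamples are nested, so one ordering of the data is optimal for every budget. In linear regression with a large full sample, a subsample much smaller than the dimension suffices for accurate estimation.

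## 1. Introduction

When a data set is too large to analyze repeatedly, one keeps $n$ of its $N$ observations and works with those. The analyst must decide which observations to keep and how to estimate the parameter from them. The subsampling is called informative if the first decision depends on the responses. The basic question is how small the estimation error can be when both decisions are made optimally.

In fixed dimension, the two decisions have mostly been studied separately. Wang et al. (2018) and Ting and Brochu (2018) optimized the sampling probabilities for the inverse probability weighted (IPW) estimator. Fithian and Hastie (2014), Wang (2019) and Han et al. (2020) obtained better unweighted estimators for logistic models. Wang and Kim (2022) showed that these are instances of the maximum sampled conditional likelihood estimator (MSCLE), which dominates the IPW estimator for any given probabilities. They left open the best probabilities, as well as the analysis of schemes that update the probabilities during sampling. Their neural network experiment, with more parameters than retained observations, also lies outside their theory.

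When the dimension $d$ is comparable to $n$, no pilot estimator is consistent, and improving the pilot becomes part of the design. Sorscher et al. (2022), Kolossov et al. (2023), Cui and Lu (2026) and Dohmatob (2026) computed the error of particular empirical risk minimizers after one or two rounds of selection. Cui et al. (2026) optimized selection schedules for online active learning. Manikantan and Bhattacharjee (2026) studied the posterior of a linear model with adaptively chosen covariates. The work closest to ours in aim is Cui et al. (2019). They bounded the performance of subsets for a noiseless perceptron by the non-rigorous replica method, and proposed a message passing heuristic that selects the worst-predicted points. Without selection, the optimal error was found by Barbier et al. (2019). To our knowledge, no exact optimum over response-dependent rules and estimators has been proved in this regime.

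In this paper we determine that optimum. Theorem 1 covers general response distributions and priors, and its lower bound applies to rules that depend on previously retained data in an arbitrary way. Theorems 2 and 3 identify the optimal rule in the standard models and attain the bound in linear time. Corollary 1 gives a closed form for linear regression.

The main difficulty is that the selection is neither ignorable nor stable: changing one observation may change every later decision. We follow the posterior one decision at a time and show that its free energy satisfies a Hamilton–Jacobi equation whose Hamiltonian is random and is set by the rule. The argument builds on the incremental method of Reeves and Pfister (2019), the conditional central limit theorem of Reeves (2017), stochastic localization (Eldan, 2013), and the weak-solution method of Mourrat (2020), which Chen and Xia (2021) extended to generalized linear models without selection.

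Section 2 defines the rules and the limiting design problem, and Section 3 states the main theorem. Section 4 derives the optimal rule and the algorithm. Section 5 gives examples and Section 6 discusses limitations. All proofs are in the appendix.

## 2. Subsampling rules and the limiting design problem

Let $(x_i,y_i)$, $i=1,\dots,N$, be independent with $x_i\sim N(0,I_d)$. Given $x_i$, the real response $y_i$ has density $f(y\mid z_i)$ with respect to a $\sigma$-finite measure $dy$, where $z_i=x_i^\top\theta/\sqrt d$ and $\|\theta\|^2=d$. The signal strength and any intercept are part of the known function $f$. We let $d\to\infty$ with
$$N/d\to T\in(0,\infty),\qquad n/d\to\alpha\in(0,\infty).$$

A *rule with $p$ passes* makes at most $pN$ inspections. At inspection $k$ it picks an index $i$ that has not been retained and a measurable function $\pi_k$ with values in $[0,1]$. Observation $i$ is then retained with probability $\pi_k(x_i,y_i)$, and $\delta_k$ is the indicator of this event.

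The *history* consists of the choices and indicators so far, the retained observations, and independent random numbers. The index and $\pi_k$ may depend on the history in any way. At most $n$ observations are retained, and an estimator is any function of the final history. Thus the only restriction is that a rejected observation leaves no trace except its rejection. Poisson subsampling with a pilot, local case-control sampling, and their multistage and fully adaptive versions are all included.

Let $\theta$ have a prior $\Pi_d$ on the sphere $\|\theta\|^2=d$, and define
$$R_d(p)=\inf\ \mathbb E\|\hat\theta-\theta\|^2/d,$$
where the infimum is over rules with $p$ passes and over estimators. If $\Pi_d$ is uniform on the sphere or on $\{\pm1\}^d$, then $R_d(p)$ is the minimax risk over that set. Indeed, a random rotation or sign change of the covariates makes the risk of any procedure constant.

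We now describe the limit. Let $(\omega_r)_{0\le r\le1}$ be a standard Brownian motion and let $y\sim f(\cdot\mid\omega_1)$. Here $\omega_r$ represents the linear predictor given by an estimator with risk $1-r$, and we call $r$ the *level*. With $\xi$ standard normal, put
$$f_r(y\mid\omega)=\mathbb E f(y\mid\omega+\sqrt{1-r}\,\xi),\qquad g_r(y,\omega)=\partial_\omega\log f_r(y\mid\omega),\qquad g_r=g_r(y,\omega_r).$$

A *design* is a randomized stopping time $\tau\in[0,1]\cup\{\infty\}$ for the filtration generated by $y$ and $\omega$. It specifies the level at which an observation is retained. Its *cost* is $T\,\mathbb P(\tau<\infty)$, and its information at level $r$ is
$$K_\tau(r)=T\,\mathbb E\big[1\{\tau\le r\}\,g_r^2\big].\tag{1}$$
The prior enters through the function $\psi$ of Assumption 3 below. Let $\psi^*(q)=\sup_{h\ge0}\{hq/2-\psi(h)\}$ and
$$\Gamma_\tau(q)=\frac12\int_0^qK_\tau(r)\,dr-\psi^*(q),\qquad 0\le q\le1.\tag{2}$$

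A level $r$ is a *record* if $\Gamma_\tau(r)=\max_{[0,r]}\Gamma_\tau$. A design is *feasible* if $\tau$ is almost surely a record whenever it is finite. This says that a level can be used for selection only once the data retained at lower levels are enough to reach it. The *value* $q(\tau)$ is the largest maximizer of $\Gamma_\tau$, which is also the largest record. Finally,
$$Q(\alpha,T)=\sup\{q(\tau):\ \tau\text{ is feasible and has cost at most }\alpha\}.\tag{3}$$

## 3. Asymptotic results

We use the following assumptions.

**Assumption 1.** The density $f(y\mid z)$ is positive and continuously differentiable in $z$. Its score $\dot\ell=\partial_z\log f$ satisfies $\int\dot\ell^2(y,z')f(y\mid z)\,dy\le Ce^{C(|z|+|z'|)}$ for all $z,z'$.

**Assumption 2.** The conditional mean $\mathbb E(\omega_1\mid y)$ is not almost surely zero.

**Assumption 3.** Let $Y_h=h\theta+B_h$, where $B$ is an independent standard Brownian motion in $\mathbb R^d$. For each $h\ge0$,
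$$\frac1d\log\int e^{Y_h^\top\vartheta-hd/2}\,\Pi_d(d\vartheta)\to\psi(h)$$
in probability, where $\psi$ is continuously differentiable and strictly convex.

Assumptions 1 and 2 hold for linear, logistic, probit and Poisson regression. Assumption 3 holds for the uniform prior on $\{\pm1\}^d$ by the law of large numbers. For the uniform prior on the sphere, Laplace's method gives $\psi(h)=\{h-\log(1+h)\}/2$, so that $2(\psi^*)'(r)=H(r)$ with
$$H(r)=r/(1-r).$$

**Theorem 1.** *Under Assumptions 1–3,*
$$1-Q(\alpha+,T)\ \le\ \inf_p\liminf_{d\to\infty}R_d(p)\ \le\ \inf_p\limsup_{d\to\infty}R_d(p)\ \le\ 1-Q(\alpha-,T-),$$
*where the signs denote one-sided limits. In particular, the optimal risk is $1-Q(\alpha,T)$ at every continuity point of $Q$.*

The function $Q$ is nondecreasing in both arguments, so almost every $(\alpha,T)$ is a continuity point.

**Remark 1.** If $\alpha\ge T$, the design $\tau=0$ is optimal, and (2) is the replica-symmetric potential of Barbier et al. (2019). Theorem 1 does not require log-concavity or the absence of phase transitions.

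**Remark 2.** The rejections contribute no term to (1), although there are of order $d$ of them. They matter only because they change the distribution of the observations that are retained.

## 4. Subsampling based on residuals

The optimization in (3) can be carried out for the most common models.

**Assumption 4.** The prior is uniform on the sphere and Assumption 1 holds. Either $y=z+e$ or $y=\operatorname{sign}(z+b+e)$, where $b$ is a constant and $e$ is independent noise with a symmetric log-concave density.

Define the *hardness* of an observation at the predictor $\omega$ as $|y-\omega|$ in the first case and $-y(\omega+b)$ in the second. Let $D_r$ be the hardness at $\omega_r$.

Fix a step $\varepsilon>0$ and put $r_0=0$. In round $k$, set $\tau=r_k$ on the event that no stop has occurred yet and $D_{r_k}>c_k$, breaking ties at random. Choose the threshold $c_k$ to make the probability of stopping as small as possible subject to
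$$K_k:=K_\tau(r_k)\ \ge\ H(r_k)+\varepsilon.\tag{4}$$
If this is possible with total cost at most $\alpha$, continue with $r_{k+1}=K_k/(1+K_k)$. Otherwise make no further stops and define $q_\varepsilon(\alpha)=r_k$. This recursion is deterministic and has $O(1/\varepsilon)$ rounds.

**Theorem 2.** *Under Assumption 4, for all $\alpha$ and $T$,*
$$Q(\alpha+,T)=Q(\alpha,T)=\lim_{\varepsilon\downarrow0}q_\varepsilon(\alpha).$$

The recursion leads to the following algorithm. Start from $m_0=0$ and $u_{-1}=0$, and perform these steps for each completed round $k$.

1. Pass through the observations not yet retained. Retain those whose hardness at $x_i^\top m_k/\sqrt d$ exceeds $c_k$, breaking ties as above, as long as fewer than $n$ have been retained.
2. For each retained $i$, compute
$$u_{k,i}=g_{r_k}\big(y_i,\ x_i^\top m_k/\sqrt d-(1-r_k)u_{k-1,i}\big).$$
Set $u_{k,i}=0$ for all other $i$.
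3. With $P_k^\perp$ the projection onto the orthogonal complement of $m_1,\dots,m_k$, update
$$m_{k+1}=m_k+(1-r_{k+1})\,P_k^\perp\sum_iu_{k,i}x_i/\sqrt d.$$

This is a form of generalized approximate message passing (Rangan, 2011). The projection plays the role of the bias adjustment in the score of the MSCLE, because the selection bias of the unweighted score lies in the span of the pilots.

**Theorem 3.** *Under Assumption 4, the last iterate $\hat\theta$ satisfies $\|\hat\theta-\theta\|^2/d\to1-q_\varepsilon(\alpha)$ in probability, uniformly over the sphere. Consequently, for all $\alpha$ and $T$,*
$$\inf_p\liminf_{d\to\infty}R_d(p)=\inf_p\limsup_{d\to\infty}R_d(p)=1-Q(\alpha,T).$$

For fixed $\varepsilon$, the algorithm uses $O(Nd)$ arithmetic operations and $O(n)$ evaluations of the scalar functions $g_{r_k}$. Hence there is no gap between the minimax risk and the risk attainable in linear time. The thresholds do not depend on $\alpha$, which only determines when the algorithm ends. The optimal subsamples for different budgets are therefore nested.

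## 5. Examples

### 5.1 Example: logistic regression

Take $y=\operatorname{sign}(z+b+e)$ with logistic noise. Local case-control sampling retains an observation with a probability that increases smoothly with its hardness. The optimal rule replaces this by a threshold and updates the pilot as it goes.

Sorscher et al. (2022) and Kolossov et al. (2023) found settings in which easy examples are better for a fixed empirical risk minimizer. Theorem 2 shows that when the estimator is also optimized, taking the hardest observations is optimal at every budget.

### 5.2 Example: linear regression

Let $y=z+e$ with $e\sim N(0,\sigma^2)$ and $\sigma>0$. Put $V_r=\sigma^2+1-r$ and $\xi_r=(y-\omega_r)/\sqrt{V_r}$. Then $g_r^2=\xi_r^2/V_r$, and $(\xi_r^2-1)/V_r$ is a martingale. Therefore
$$K_\tau(r)=T\,\mathbb E\Big[1\{\tau\le r\}\Big\{\frac{\xi_\tau^2-1}{V_\tau}+\frac1{V_r}\Big\}\Big].\tag{5}$$

**Corollary 1.** *If $T\to\infty$ and $2\alpha\log T\to u\in(0,\infty)$, then the minimax risk $1-Q(\alpha,T)$ converges to the solution $v\in(0,1)$ of*
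$$\sigma^2(1/v-1)+\log(1/v)=u.$$

Thus any fixed accuracy can be reached with $n$ of order $d/\log(N/d)$, which is smaller than the number of parameters.

Formula (5) also evaluates the usual designs in this limit. If each observation is inspected once and retained with probability proportional to its absolute residual, as in gradient-norm sampling, then $K_\tau=O(\alpha)$ and $1-q(\tau)\to1$. If the pilot is computed from a uniform subsample and is never updated, its level tends to zero. The best limit of $1-q(\tau)$ is then $\{1+u/(1+\sigma^2)\}^{-1}$. For small $\sigma$ this is about $1/(1+u)$, whereas the minimax risk is about $e^{-u}$.

## 6. Discussion

We have found the best risk attainable by informative subsampling in the proportional regime, and a simple procedure that attains it in the standard models.

The results assume a correctly specified single-index model with Gaussian covariates of known covariance. The lower bound applies to the MSCLE and to every other estimator. The upper bound uses the covariate distribution, which the MSCLE leaves unspecified, and we do not determine the price of not knowing it. Outside Assumption 4, our optimal procedure uses posterior means and need not run in polynomial time. Multi-class responses, misspecified models, and a number of passes that grows with $d$ remain open.

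## Appendix A. Proofs and technical details

### A.1 Preliminaries

Throughout, $\xi$ is an independent standard normal variable and $C$ does not depend on $d$. Write $\dot\ell=\dot\ell(y,\omega_1)$ and $F=\mathbb E\dot\ell^2$. The *past* at level $r$ is generated by $y$, $(\omega_u)_{u\le r}$ and the randomization of the design.

The variable $g_r$ is the conditional expectation of $\dot\ell$ given the past. Hence $g$ is a martingale, $K_\tau$ is nondecreasing, and
$$\mathbb E(1_Eg_r^2)\le\mathbb E(1_E\dot\ell^2)\quad\text{for every event }E\text{ in the past at level }r.\tag{A.1}$$
Gaussian integration by parts shows that $\omega_1-\omega_r$ has conditional mean $(1-r)g_r$.

Let $\mathsf P$, with expectation $\mathsf E$, be the reference law under which $y$ has its marginal distribution but is independent of $x\sim N(0,I_d)$ and of $\omega$. Define
$$L_r(y,\omega)=\frac{f_r(y\mid\omega)}{f_0(y\mid0)},\qquad L=L_1,\qquad L_\theta(x,y)=L(y,x^\top\theta/\sqrt d),\qquad P_\theta b=\mathsf E(bL_\theta).$$
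We abbreviate $L_r(y,\omega_r)$ to $L_r$, and put $\chi(u,v)=u\log(u/v)-u+v$. Under $\mathsf P$ we have $dL_r=L_rg_r\,d\omega_r$. By Itô's formula, for bounded $a$ in the past at level $s\le q$,
$$\mathsf E\{a\,\chi(L_q,L_s)\}=\frac12\int_s^q\mathbb E(ag_r^2)\,dr.\tag{A.2}$$

Assumption 1 bounds $\mathsf E[L(y,z)\log^2\{L(y,z)/L(y,z')\}]$ uniformly over all couplings of standard normal variables $z,z'$ independent of $y$. Since $u\log_+^2(u/v)$ is jointly convex,
$$\mathsf E\{u\log_+^2(u/v)\}\le C\tag{A.3}$$
whenever $u$ and $v$ are mixtures of the functions $L_\theta$, and also for $(u,v)=(L_q,L_s)$.

For $A>1$, let $\chi_A(u,v)=v\chi(t,1)$, where $t$ is $u/v$ clipped to $[1/A,A]$. This function is Lipschitz and homogeneous of degree one, and
$$0\le\chi-\chi_A\le\{u\log_+^2(u/v)+2v\}/\log A.\tag{A.4}$$

A *potential* is a function $\Gamma=\Psi-\psi^*$ on $[0,1]$ with $\Psi$ convex, nondecreasing and $C$-Lipschitz. Let $\hat q(h)$ be the largest maximizer of $\Gamma(q)+hq/2$. We note that $0\le2\psi'<1$, by (A.5) below and strict convexity.

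**Lemma 1.** *(i) Adding a nondecreasing function to $\Gamma$ does not decrease $\hat q(h)$. For $h'>h$, every maximizer of $\Gamma(q)+h'q/2$ is at least $\hat q(h)$.*

*(ii) We have $\hat q(h)=2\psi'\{h+2\Psi'_+(\hat q(h))\}$. Hence $\hat q(h)\le2\psi'(h+2C)<1$, and $\hat q(2h)\ge\hat q(h)+c$ for $h>0$, where $c>0$ depends only on $h$, $C$ and $\psi$.*

*Proof.* Part (i) is immediate. If $\kappa/2$ is a subgradient of $\Psi$ at $\hat q(h)$, then $\hat q(h)$ also maximizes $(h+\kappa)q/2-\psi^*(q)$. This gives the identity; when $h+\kappa=0$, use that $\hat q(h)$ is the largest maximizer. The rest follows because $\Psi'_+$ is nondecreasing and $\psi'$ is continuous and strictly increasing. ∎

**Lemma 2.** *Let $\tau$ be feasible and let $\eta>0$. There is a design with the same cost and with finitely many levels $r_1<\dots<r_J<1$ that has the following property. Let $\Gamma^{(j)}$ be its potential when only the first $j$ levels are used, and put $r_{J+1}=q(\tau)$. Then, for $0\le j\le J$, every maximizer of $\Gamma^{(j)}(q)+\eta q/2$ exceeds $r_{j+1}$.*

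*Proof.* Round $\tau$ up to a multiple of $\gamma$, and let the $r_j$ be the finite values taken with positive probability. There is a record $r$ of $\Gamma_\tau$ in $(r_{j+1}-\gamma,r_{j+1}]$.

On $[0,r]$, passing from $\Gamma_\tau$ to $\Gamma^{(j)}$ removes the information of each stop on an interval of length at most $\gamma$. So $0\le\Gamma_\tau-\Gamma^{(j)}\le\gamma TF/2$ there, by (A.1). For the potential $\Gamma^{(j)}$ this gives $\hat q(\eta/3)\ge r-3\gamma TF/\eta$. By Lemma 1(ii), $\hat q(2\eta/3)>r+\gamma$ when $\gamma$ is small. Now apply Lemma 1(i). ∎

The next lemma lets us handle arbitrary selection functions.

**Lemma 3.** *Let $v$ be a random vector independent of $x$, with $\|v\|^2\le d$, mean $m$ and covariance $\Sigma$. Put $s=\|m\|^2/d$, $q=\|v\|^2/d$, $\epsilon=\|\Sigma\|_F/d$ and $\omega=x^\top m/\sqrt d$. For a bounded function $\varphi(\omega,\omega';v)$ that is 1-Lipschitz in $\omega'$, let*
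$$\Delta=\varphi(\omega,x^\top v/\sqrt d;v)-\mathbb E_\xi\,\varphi\big(\omega,\omega+\sqrt{(q-s)_+}\,\xi;v\big).$$
*Then $\mathbb E(s-q)_+\le2\epsilon^{1/2}$ and $\mathbb E_x|\mathbb E_v\Delta|\le C\epsilon^{1/4}$. If $\varphi$ also depends on $y$, then $\mathbb E_v|\mathsf E(b\Delta)|\le C\epsilon^{1/4}$ for every function $b(x,y)$ with $|b|\le1$.*

*Proof.* Write $v-m=\beta m/\|m\|+v^\perp$ with $v^\perp\perp m$, taking $\beta=0$ if $m=0$. Then $\mathbb E\beta^2\le\epsilon d$ and $q-s\ge-2|\beta|/\sqrt d$, which proves the first claim.

Also $\|v^\perp\|^2/d$ differs from $(q-s)_+$ by at most $4|\beta|/\sqrt d$. At an $L^1$ cost of $C\epsilon^{1/4}$, we may therefore replace $\Delta$ by the variable $\Delta'$ obtained by centering $\varphi(\omega,\omega+x^\top v^\perp/\sqrt d;v)$ conditionally on $(\omega,v)$.

The covariance of 1-Lipschitz functions of two jointly normal variables is at most the absolute covariance of those variables. With $\tilde v$ an independent copy of $v$, it follows that
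$$\mathbb E_x(\mathbb E_v\Delta')^2\le\mathbb E|\langle v^\perp,\tilde v^\perp\rangle|/d\le\epsilon.$$
This proves the second claim. For the third, apply the second for each $y$ to $\varphi$ multiplied by the sign of $\mathsf E(b\Delta)$, which is a function of $v$. ∎

### A.2 The posterior under an arbitrary rule

The *survival function* of an unretained observation is the product of $1-\pi_l$ over its earlier inspections. Let $\bar\pi_k$ be the survival function of the observation inspected at step $k$, and put $\pi_k'=\bar\pi_k\pi_k$ and $\bar\pi_k^+=\bar\pi_k-\pi'_k$.

By induction on $k$, the unretained observations are independent given $\theta$ and the history, and the inspected one has $\mathsf P$-density $\bar\pi_kL_\theta/P_\theta\bar\pi_k$. Step $k$ therefore multiplies the likelihood by $L_\theta/P_\theta\bar\pi_k$ if $\delta_k=1$, and by $P_\theta\bar\pi_k^+/P_\theta\bar\pi_k$ otherwise. We pad the rule to $M=pN$ steps with idle steps, which contribute zero to all sums.

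Call a rule *regular* if, for some fixed $\beta>0$, each $\bar\pi_k^+$ either vanishes or satisfies $\mathsf E\bar\pi_k^+\ge\beta$. Since $L>0$, the integrals of nonzero survival functions against $L_\theta$ or $L_r$ are then bounded below. In this subsection the rule is regular, and constants may depend on $\beta$ and $p$.

Fix $0<\eta<\eta'$, and allow the rule to use the side information $(Y_h)_{h\le\eta}$. For $h\ge\eta$, let $\mathcal F_{k,h}$ be generated by the history before step $k$ and by $(Y_u)_{u\le h}$. Given $\mathcal F_{k,h}$, let $m_k(h)$ and $\Sigma_k(h)$ be the posterior mean and covariance. Let $Z_k(h)$ be the integral against $\Pi_d$ of $e^{Y_h^\top\vartheta-hd/2}$ times the likelihood. Put
$$q_k(h)=\|m_k(h)\|^2/d,\qquad\epsilon_k(h)=\mathbb E\|\Sigma_k(h)\|_F/d.$$
For fixed $k$, the standard filtering equations (Liptser and Shiryaev, 2001) give a Brownian motion $W$ such that
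$$dm_k=\Sigma_k\,dW,\qquad d\log Z_k=\tfrac12\|m_k\|^2\,dh+m_k^\top dW.\tag{A.5}$$
Since $\|m_k\|^2\le d$, we obtain $\int_\eta^\infty\epsilon_k^2(h)\,dh\le1/d$. We can therefore choose a deterministic $h_0=h_0(d)\in[\eta,\eta']$ with $d^{-1}\sum_k\epsilon_k(h_0)\to0$.

Write $m_k=m_k(h_0)$, $s_k=q_k(h_0)$ and $\omega^k=x^\top m_k/\sqrt d$. With the history held fixed, define
$$\rho_k=\mathsf E\{\bar\pi_kL_{s_k}(y,\omega^k)\},\qquad a_k(\omega,y)=\mathsf E(\pi_k'\mid\omega^k=\omega,y)/\rho_k,$$
$$\bar a_k=\mathbb E\,a_k(\omega_{s_k},y),\qquad\Psi_k^\circ(q)=\frac12\int_{s_k}^{q\vee s_k}\mathbb E\{a_k(\omega_{s_k},y)g_r^2\}\,dr.$$
The functions $a_k$ are uniformly bounded. Finally, let
$$I_k(h)=\log\frac{Z_{k+1}(h)}{Z_k(h)}-\log\frac{Z_{k+1}(h_0)}{Z_k(h_0)}.$$

**Lemma 4.** *There is a bounded nondecreasing function $\Omega$, independent of $d$, with $\Omega(0+)=0$, such that the following hold for $h\ge h_0$.*

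*(a) For every $\mathcal F_{k,h_0}$-measurable function $b(x,y)\in[0,1]$,*
$$\mathbb E\big|P_\theta b-\mathsf E\{bL_{s_k}(y,\omega^k)\}\big|\le\Omega(\epsilon_k(h_0)).$$

*(b) We have $\mathbb E\{I_k^2(h)\mid\mathcal F_{k,h}\}\le C$, and*
$$\mathbb E\big|\mathbb E\{I_k(h)\mid\mathcal F_{k,h}\}-\Psi_k^\circ(q_k(h))\big|\le\Omega(\epsilon_k(h_0)+\epsilon_k(h)).$$

*Proof.* Choose a bounded Lipschitz function $\tilde L\ge0$, and let $\zeta=\mathsf E|L-\tilde L|(y,\xi)$. Let $\tilde L_r$ be the Gaussian smoothing of $\tilde L$ that corresponds to $L_r$. In every use below the total argument of $L$ is standard normal, so exchanging $L$ and $\tilde L$ costs at most $\zeta$ in $L^1(\mathsf P)$.

Part (a) follows from the last claim of Lemma 3, with $v=\theta$ and $\varphi=\tilde L$, on optimizing over $\tilde L$.

For (b), let $u_h$ be the posterior mean of $L_\theta/P_\theta\bar\pi_k$ given $\mathcal F_{k,h}$, and put $p_h=\mathsf E(\bar\pi_k^+u_h)$. Given $\mathcal F_{k,h}$, the next outcome is a retained observation with density $\pi_k'u_h$, or a rejection with probability $p_h$. The variable $I_k(h)$ is the log-likelihood ratio of this law to the corresponding law at $h_0$.

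By regularity, (A.3) holds for $(u_h,u_{h_0})$, and $p_h,p_{h_0}$ are both zero or both bounded below. This bounds the second moment of the positive part of $I_k$. The negative part is controlled by $\mathbb E(e^{-I_k}\mid\mathcal F_{k,h})\le1$. Moreover,
$$\mathbb E\{I_k(h)\mid\mathcal F_{k,h}\}=\mathsf E\{\pi_k'\chi(u_h,u_{h_0})\}+\chi(p_h,p_{h_0}).$$
By (a), $P_\theta\bar\pi_k^+/P_\theta\bar\pi_k$ is close in $L^1$ to an $\mathcal F_{k,h_0}$-measurable number. So are its conditional means $p_h$ and $p_{h_0}$, and hence the second term is small.

We transform the first term in four steps, writing $s=s_k$ and $q=q_k(h)$.

1. Replace $\chi$ by $\chi_A$. By (A.3) and (A.4), the cost is $C/\log A$.
2. Use (a) to replace $P_\theta\bar\pi_k$ by $\rho_k$. Then apply the second claim of Lemma 3, with $v=\theta$, under each of the two posteriors. This replaces $\rho_ku_{h_0}$ by $\tilde L_s(y,\omega^k)$, and $\rho_ku_h$ by $\tilde L_q(y,x^\top m_k(h)/\sqrt d)$. By the first claim of Lemma 3, we may also change the subscript $q$ to $q\vee s$.
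3. Given $\mathcal F_{k,h_0}$, the vector $v=m_k(h)$ has mean $m_k$ and covariance at most $\Sigma_k(h_0)$. Apply the last claim of Lemma 3 with $b=\pi'_k$ and $\varphi=\chi_A\{\tilde L_{q\vee s}(y,\omega'),\tilde L_s(y,\omega)\}$. The term becomes $\mathsf E\{a_k(\omega_s,y)\chi_A(\tilde L_{q\vee s},\tilde L_s)\}$.
4. Restore $L$ and $\chi$. By (A.2), the result is $\Psi_k^\circ(q)$.

The total $L^1$ error is at most $C/\log A+C_A\zeta+C_{A,\tilde L}\{\epsilon_k(h_0)+\epsilon_k(h)\}^{1/4}$. Taking the infimum over $A$ and $\tilde L$ gives $\Omega$. ∎

Part (a) and the martingale law of large numbers imply that
$$d^{-1}\sum_k(\delta_k-\bar a_k)\to0\quad\text{in probability}.\tag{A.6}$$

**Proposition 1.** *Let $\Psi_k$ be $\mathcal F_{k,h_0}$-measurable, convex, nondecreasing and uniformly Lipschitz functions such that*
$$d^{-1}\sum_k\mathbb E\sup_{q\ge s_k}|\Psi_k(q)-\Psi_k(s_k)-\Psi_k^\circ(q)|\to0.\tag{A.7}$$
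*Let $\hat q_k(h)$ correspond to the potential $\Gamma_k=d^{-1}\sum_{l<k}\Psi_l-\psi^*$. Then*
$$\max_{k\le M}\ \mathbb E\int_{h_0}^\infty|q_k(h)-\hat q_k(h)|\,e^{-h}\,dh\to0.$$

*Proof.* Let $\nu(dh)=e^{h_0-h}dh$ on $[h_0,\infty)$, and define
$$w_k(h)=\frac1d\Big\{\log Z_0(h)+\sum_{l<k}I_l(h)+\sum_{l<k}\Psi_l(s_l)\Big\}-\max_q\{\Gamma_k(q)+hq/2\},$$
$$J_k=\mathbb E\int w_k^2\,d\nu.$$
Assumption 3 and the bound $|\log Z_0(h)|\le\sqrt d\,\|Y_h\|+hd/2$ give $J_0\to0$.

*Step 1: $q_k$ is almost monotone.* Lemma 3 gives $\mathbb E\{q_k(h)-q_k(h')\}_+\le2\epsilon_k^{1/2}(h)$ for $h<h'$. Let $\tilde q_k$ be the nondecreasing rearrangement of $q_k$ with respect to $\nu$.

For each $t$, the sets $\{q_k>t\ge\tilde q_k\}$ and $\{\tilde q_k>t\ge q_k\}$ have the same measure $\mu_t$, and the first lies to the left of the second. Hence
$$\Big(\int|q_k-\tilde q_k|\,d\nu\Big)^2\le4\int_0^1\mu_t^2\,dt\le4\iint_{h<h'}\{q_k(h)-q_k(h')\}_+\,d\nu\,d\nu.$$
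The expectation of the right side tends to zero uniformly in $k$.

Set $\tilde w_k(h)=w_k(h_0)+\frac12\int_{h_0}^h(\tilde q_k-\hat q_k)\,du$. The stochastic integral in (A.5), divided by $d$, has variance at most $h/d$. Therefore $\mathbb E\int(w_k-\tilde w_k)^2\,d\nu\to0$ uniformly in $k$.

*Step 2: one increment.* From step $k$ to step $k+1$, the maximum in the definition of $w_k$ increases by an amount between $\Psi_k(\hat q_k)/d$ and $\Psi_k(\hat q_{k+1})/d$. Its derivative in $h$ is $\hat q_k/2$. Since $\hat q_{k+1}\ge\hat q_k$, this gives $\int_{h_0}^\infty|\hat q_{k+1}-\hat q_k|\,dh\le C/d$.

The variable $w_k(h)$ is $\mathcal F_{k,h}$-measurable. Thus Lemma 4, (A.7) and Step 1 yield
$$J_{k+1}-J_k=\frac2d\,\mathbb E\int w_k\{\Psi_k(\tilde q_k)-\Psi_k(\hat q_k)+e_k\}\,d\nu+O(d^{-2}),$$
where the errors $e_k$ are bounded and $d^{-1}\sum_k\mathbb E\int e_k^2\,d\nu\to0$.

*Step 3: Gronwall's inequality.* Write $\Psi_k(\tilde q_k)-\Psi_k(\hat q_k)=b(\tilde q_k-\hat q_k)=2b\tilde w_k'$, where
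$$b=\int_0^1(\Psi_k)'_+\{t\tilde q_k+(1-t)\hat q_k\}\,dt.$$
The function $b$ is nonnegative, bounded and nondecreasing in $h$. Integration by parts gives $\int b\,(\tilde w_k^2e^{-h})'\,dh\le0$, and so
$$\int2b\,\tilde w_k\tilde w_k'\,d\nu\le C\int\tilde w_k^2\,d\nu.$$
It follows that $J_{k+1}\le(1+C/d)J_k+o_k/d$, with $o_k\ge0$ and $d^{-1}\sum_ko_k\to0$. Since $M=O(d)$, we conclude that $\max_kJ_k\to0$.

Finally, $\tilde w_k$ is a difference of two convex, uniformly Lipschitz functions. By Helly's theorem, if it is small in $L^2(\nu)$ then its derivative is small in $L^1(\nu)$. Together with Step 1, this proves the claim. ∎

### A.3 Proof of Theorem 1: the lower bound

Fix $p$ and a sequence of rules.

*Step 1: reduction to regular rules.* Whenever an inspection would leave $\mathsf E\bar\pi_k^+<\beta$, retain the observation with certainty, and simulate the original rule on it from then on. The new rule is regular and knows the history of the old one.

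Let $\beta'=\sup\{P_\theta b:0\le b\le1,\ \mathsf Eb<\beta\}$. It does not depend on $\theta$ or $d$, and it tends to zero with $\beta$. For one observation with survival function $\bar\pi$, the process $1\{\text{not retained}\}/P_\theta\bar\pi$ is a nonnegative supermartingale given $\theta$, starting at one. So the observation is retained unnecessarily with probability at most $\beta'$. Except with probability $\sqrt{\beta'}$, the new rule therefore retains at most $n+\sqrt{\beta'}N$ observations. Put $\alpha'=\alpha+\sqrt{\beta'}\,T$.

*Step 2: levels.* Apply Proposition 1 with $\eta'=2\eta$ and $\Psi_k=\Psi_k^\circ$, and write $\hat q_k=\hat q_k(3\eta)$. Average over $h\in[2\eta,3\eta]$ and use the first claim of Lemma 3. This shows that the Bayes risk is at least $1-\mathbb E\hat q_M-o(1)$, and that
$$d^{-1}\sum_k\mathbb E(s_k-\hat q_k)_+\to0.\tag{A.8}$$

Let $\sigma_k=s_k\vee\hat q_k$. With the history fixed, define a measure $\mu_d$ on $[0,1]\times\mathbb R^2$ by
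$$\int\Xi\,d\mu_d=\frac1{Td}\sum_k\mathsf E\{a_k(\omega_{s_k},y)\,\Xi(\sigma_k,\omega_{\sigma_k},y)\}.$$
For a measure $\mu$, define its cost as $T\int L_s(y,\omega)\,d\mu$ and its potential as $T\int\Xi_q\,d\mu-\psi^*(q)$, where
$$\Xi_q(s,\omega,y)=\mathsf E\{\chi(L_{q\vee s},L_s)\mid\omega_s=\omega,y\}.$$
If $\mu$ is the $\mathsf P$-law of $(\tau,\omega_\tau,y)$ on $\{\tau<\infty\}$, these are the cost and potential of $\tau$, by (A.2) and the strong Markov property.

The cost of $\mu_d$ is $d^{-1}\sum_k\bar a_k$. Its potential is
$$d^{-1}\sum_l\{\Psi_l(q\vee\hat q_l)-\Psi_l(\hat q_l)\}-\psi^*(q).$$
The sequence $\hat q_k$ is nondecreasing. On $[\hat q_{k-1},\hat q_k]$, with $\hat q_{-1}=0$, this potential differs from $\Gamma_k$ by a constant. Consequently every $\hat q_k$ is a record of the potential of $\mu_d$ plus $3\eta q/2$.

*Step 3: $\mu_d$ satisfies the inequalities of a stopping distribution.* Let $\mathcal S$ be the set of $\mathsf P$-laws of $(\tau,\omega_\tau,y)$ on $\{\tau<\infty\}$, over all designs. We claim that, for every bounded Lipschitz function $\Xi$,
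$$\int\Xi\,d\mu_d\le U_0+o_P(1),\qquad U_0=\sup_{\mu\in\mathcal S}\int\Xi\,d\mu.\tag{A.9}$$

Let $U(s,\omega,y)$ be the value under $\mathsf P$ of optimal stopping from $(s,\omega)$, with reward $\Xi$ and with reward zero for never stopping. Then $U\ge\Xi\vee0$, the process $U(s,\omega_s,y)$ is a supermartingale, and $\mathsf EU(0,0,y)=U_0$. The function $U$ is bounded, Lipschitz in $\omega$, and $1/2$-Hölder in $s$. Put $U^k=U(s_k,\omega^k,y)$ and
$$A_k=\frac{\mathsf E(\pi_k'U^k)}{P_\theta\bar\pi_k},\qquad B_k=\frac{\mathsf E(\bar\pi_kU^k)}{P_\theta\bar\pi_k},\qquad B_k^+=(1-\delta_k)\frac{\mathsf E(\bar\pi_k^+U^k)}{P_\theta\bar\pi_k^+},$$
with $0/0=0$. These variables are bounded and nonnegative. The conditional mean of $B_k^+$ given $\theta$ and $\mathcal F_{k,h_0}$ is $B_k-A_k$. Hence
$$\sum_kA_k=\sum_k(B_k-B_k^+)+o_P(d).$$

At the first inspection of an observation, $B_k\le U_0$. Let $k'$ be the next inspection of the observation inspected at step $k$, or $M$ if there is none. It is a stopping time, so given $\mathcal F_{k,h_0}$ the vector $m_{k'}$ has mean $m_k$ and covariance at most $\Sigma_k(h_0)$. Apply Lemma 3 with $v=m_{k'}$, $b=\bar\pi_k^+$ and $\varphi=U(s_{k'}\vee s_k,\omega',y)$. The supermartingale property then gives
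$$\mathbb E\big[(B_{k'}-B_k^+)_+1\{k'<M\}\big]\le C\epsilon_k^{1/4}(h_0).$$
Telescoping along the inspections of each observation yields $\sum_kA_k\le NU_0+o_P(d)$.

On the other hand, the supermartingale property and Lemma 4(a) give
$$Td\int\Xi\,d\mu_d\le\sum_k\mathsf E(\pi_k'U^k)/\rho_k=\sum_kA_k+o_P(d).$$
This proves (A.9).

*Step 4: passage to the limit.* Let $\eta=\eta_d\to0$ so slowly that the preceding statements remain true. In (A.9), use a countable set of Lipschitz functions that is dense among the continuous functions vanishing at infinity.

Suppose that $\hat q_M\ge q$ with probability at least $2\sqrt{\beta'}$ along a subsequence. By (A.6) and a diagonal argument, we can select histories for which $\hat q_M\ge q$, the cost of $\mu_d$ is at most $\alpha'+o(1)$, the average in (A.8) tends to zero, and all the inequalities (A.9) hold in the limit.

The measures $\mu_d$ are bounded by a constant times a mixture over $s$ of the $\mathsf P$-laws of $(s,\omega_s,y)$. They are therefore tight, and any weak limit point $\mu$ obeys the same bound. This bound allows us to approximate $L$ by $\tilde L$ and $\chi$ by $\chi_A$ uniformly in $d$. So the costs converge, and the convex parts of the potentials converge uniformly.

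By Lemma 1(ii), the $\hat q_k$ stay in a compact interval on which $\psi^*$ is continuous. Their limit points are thus records of the potential of $\mu$, and one of them is at least $q$. By (A.8), the level marginal of $\mu$ is carried by these records.

Randomized stopping times form a convex set that is compact in a topology for which expectations of bounded continuous processes at the stopping time are continuous (Baxter and Chacon, 1977). Hence $\mathcal S$ is convex and weakly compact. Now (A.9) and the Hahn–Banach theorem give $\mu\in\mathcal S$; this is the type of characterization used by Rost (1971).

Thus $\mu$ comes from a feasible design with cost at most $\alpha'$ and value at least $q$. We conclude that
$$\liminf R_d(p)\ge1-Q(\alpha',T)-2\sqrt{\beta'}.$$
Letting $\beta\to0$ proves the lower bound. ∎

### A.4 Proof of Theorem 1: the upper bound

Fix a small $\gamma>0$. Retain $n_0=\lfloor\gamma d\rfloor$ observations as a uniform pilot. On the remaining data we implement a feasible design $\tau$ for $(\alpha-2\gamma,T-\gamma)$.

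*Step 1: side information from the pilot.* Let $t(y)\in\{\pm1\}$ be the sign of $\mathbb E(\omega_1\mid y)$. Then $\kappa=\mathbb E\{t(y)\omega_1\}>0$ by Assumption 2. Form
$$V=n_0^{-1/2}\sum_{i\le n_0}t(y_i)x_i.$$
Given $\theta$, the component of $V$ orthogonal to $\theta$ is standard normal. It is independent of the component along $\theta$, which has mean $\kappa\sqrt{n_0}$ and variance at most one.

Let $G$ be an independent standard normal vector and let $b^2=2\eta d/(\kappa^2n_0)$. Then $bV+\sqrt{1-b^2}\,G$ is within total variation distance $Cb$ of $N(\sqrt{2\eta}\,\theta,I_d)$. Rescaling and adding a Brownian bridge simulates $(Y_h)_{h\le2\eta}$. The loss is bounded, so we may assume that this process is available, at a cost of $C\sqrt{\eta/\gamma}$ in risk.

*Step 2: the rule.* Take the design of Lemma 2. By the Markov property, we may assume that it stops at $r_j$ with a conditional probability $\mathsf p_j(\omega_{r_1},\dots,\omega_{r_j},y)$. The conclusion of Lemma 2 is stable under small uniform changes of the potentials. By $L^1$ approximation and (A.1), we may thus take the $\mathsf p_j$ Lipschitz and bounded away from one, with cost below $\alpha-\gamma$.

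Choose $\eta=\eta_0<\dots<\eta_{J+1}=2\eta$, and put $r_0=0$ and $\tilde m_0=0$. We shall construct pilots $\tilde m_j$, using the first $j-1$ passes and $(Y_h)_{h\le\eta_j}$, such that
$$\langle\tilde m_l,\tilde m_j\rangle=r_{l\wedge j}\,d,\qquad\langle\tilde m_j,\theta\rangle/d\to r_j\ \text{ in probability}.\tag{A.10}$$
Pass $j$ inspects every remaining observation with
$$\pi=\mathsf p_j(x^\top\tilde m_1/\sqrt d,\dots,x^\top\tilde m_j/\sqrt d,\,y).$$
This rule is regular.

*Step 3: induction.* Suppose that $\tilde m_1,\dots,\tilde m_j$ have been constructed, where $j\ge0$. Apply Section A.2 to the first $j$ passes, with $\eta_j$ in place of $\eta$ and with some $\eta'\in(\eta_j,\eta_{j+1})$.

Consider a step $k$ in pass $l\le j$. Taking conditional expectations in (A.10) gives $\langle\tilde m_i,m_k\rangle/d\to r_i$ for $i\le l$, in $L^1$ and uniformly in $k$. In particular $s_k\ge r_l-o_P(1)$. Hence the normal vector $(x^\top\tilde m_1,\dots,x^\top\tilde m_l,x^\top m_k)/\sqrt d$ can be coupled with $(\omega_{r_1\wedge s_k},\dots,\omega_{r_l\wedge s_k},\omega_{s_k})$ so that the last coordinates agree and the others are $o_P(1)$ apart in $L^2$.

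Let $\tau'$ denote the finite design. By Lipschitz continuity and (A.1)–(A.3), condition (A.7) holds with
$$\Psi_k(q)=\frac1{2\,\mathbb P(\tau'\ge r_l)}\int_{r_l}^{q\vee r_l}\mathbb E[1\{\tau'=r_l\}g_r^2]\,dr.$$
The same coupling gives $\bar a_k\to\mathbb P(\tau'=r_l\mid\tau'\ge r_l)$. Applying (A.6) pass by pass, the number of inspections in pass $l$ is $(T-\gamma)\,\mathbb P(\tau'\ge r_l)\,d+o_P(d)$. So the potential after pass $j$ converges to $\Gamma^{(j)}$.

By Proposition 1 and Lemma 2, there is a deterministic $h\in[\eta',\eta_{j+1}]$ at which the posterior mean $m$ after pass $j$ satisfies
$$\|m\|^2/d\ge r_{j+1}-o_P(1),\qquad\langle m,\theta-m\rangle/d=o_P(1).$$
For the second property, choose $h$ so that $\epsilon_k(h)\to0$ as well.

If $j<J$, let $w$ be the component of $m$ orthogonal to the earlier pilots. Both $\|w\|^2/d$ and $\langle w,\theta\rangle/d$ equal $\|m\|^2/d-r_j+o_P(1)$. Put $\Delta=r_{j+1}-r_j$ and $\varrho^2=1\wedge(\Delta d/\|w\|^2)$. Let $e$ be a uniform unit vector orthogonal to $w$ and to the earlier pilots. Then
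$$\tilde m_{j+1}=\tilde m_j+\sqrt{\Delta d}\,\big(\varrho\,w/\|w\|+\sqrt{1-\varrho^2}\,e\big)$$
satisfies (A.10), with $\tilde m_{j+1}=\tilde m_j$ when $\Delta=0$.

If $j=J$, output $m$. Its risk is at most $1-q(\tau)+o(1)$. By (A.6), the budget is exceeded with probability tending to zero, and on that event we simply stop retaining observations. Let $\eta\to0$, optimize over $\tau$, and let $\gamma\to0$. ∎

### A.5 Proof of Theorem 2

Let $p_r$ and $\Phi_r$ be the density and distribution function of $e+\sqrt{1-r}\,\xi$. Both are log-concave, and $f_r(y\mid\omega_r)$ equals $p_r(D_r)$ or $\Phi_r(-D_r)$ in the two models. So $g_r^2$ is a nondecreasing function of $D_r$. Also $g_r':=\partial_\omega g_r(y,\omega_r)$ lies in $[-1/(1-r),0]$; the lower bound holds for every Gaussian convolution.

The process $D$ is Markov with respect to the past. Its transition density from $u$ at level $s$ to $u'$ at level $r$ is $\cosh\{uu'/(r-s)\}$ or $\exp\{uu'/(r-s)\}$, times functions of $u$ and of $u'$ separately. These kernels are totally positive of order two. Hence both the forward and the backward transitions are stochastically increasing (Karlin, 1968).

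Call a design with finitely many levels *hardest-first* if at each level it stops the remaining paths with the largest $D$.

*Step 1: if a hardest-first design has last level $s$, then $(1-r)K_\tau(r)$ is nonincreasing on $[s,1)$.* By induction over the levels and backward monotonicity, $w(u)=\mathbb P(\tau\le s\mid D_r=u)$ is nondecreasing. We have $g_r^2+g_r'=\partial_\omega^2f_r/f_r$. Thus $\mathbb E[1\{\tau\le s\}(g_r^2+g_r')]$ equals
$$2\int_0^\infty w(u)p_r''(u)\,du\qquad\text{or}\qquad\mathbb E\big[\{w(t)-w(-t)\}\,p_r'(-t)\big],\quad t=|\omega_r+b|,$$
in the two models. Both are nonnegative, because $p_r'(-t)=-p_r'(t)\ge0$ for $t\ge0$. Itô's formula for the martingale $g$ now gives
$$K_\tau'(r)=T\,\mathbb E[1\{\tau\le s\}g_r'^2]\le\frac{T\,\mathbb E[1\{\tau\le s\}(-g_r')]}{1-r}\le\frac{K_\tau(r)}{1-r}.$$

*Step 2: a comparison.* Let $S_r$ be the sub-probability law of $D_r$ on $\{\tau>r\}$, so that $K_\tau(r)=T(\mathbb Eg_r^2-\int g_r^2\,dS_r)$. Write $S\succeq S'$ if $S(-\infty,u]\ge S'(-\infty,u]$ for all $u$. The transitions preserve this order.

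Suppose $S\succeq S'$, and let $S^-$ be the lowest part of $S$ with the same mass as $S'$. Then
$$S^-\succeq S',\qquad\int g_r^2\,dS^-\le\int g_r^2\,dS'.\tag{A.11}$$
By induction over the levels, replacing a finite design by the hardest-first design with the same stopping masses does not decrease its information at any level. Similar comparisons are used in the inverse first-passage problem (Klump and Kolb, 2023).

*Step 3: a competitor with slack.* Let $\tau$ be feasible with cost at most $\alpha'$ and value $q$. Fix $\gamma\in(0,1)$, apply Lemma 2 with $\eta=\gamma^2/2$, and make the resulting design hardest-first.

Let $K^{(j)}$ be the information from its first $j$ levels. By Lemma 1, the corresponding maximizer $\hat q=\hat q(\eta)$ exceeds $r_{j+1}$ and satisfies $K^{(j)}(\hat q)+\eta=H(\hat q)$. For $r\in[r_j,r_{j+1}]$, with $r_0=0$, Step 1 gives
$$(1-r)\{K^{(j)}(r)+\eta\}\ge\hat q\ge r.$$
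So the information of this design is at least $H-\eta$ on $[0,q]$.

The design $\tau\equiv0$ has value at least $q$. By the same argument, its information at $r\le q$ is at least $H(r)+q-r$. Mix the two designs with probabilities $1-\gamma$ and $\gamma$. The result has cost at most $\alpha'+\gamma T$, and its information is at least $H+\gamma^2/2$ on $[0,q-\gamma]$.

*Step 4: the recursion does at least as well.* Run the recursion with budget $\alpha'+\gamma T$ and step $\varepsilon\le\gamma^2/2$. We show by induction that, while $r_k\le q-\gamma$, its law $S_{r_k}$ dominates that of the competitor.

This holds before the stops of round $k$, because the transitions preserve the order. By (A.11), leaving only the lowest part with the competitor's mass would satisfy both (4) and the budget. The recursion stops as little as possible, so it leaves at least that part. Hence
$$q_\varepsilon(\alpha'+\gamma T)\ge q-\gamma.$$

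*Step 5: continuity in the budget.* Let $\alpha''>\alpha$ and
$$\Delta=T\sup\{\mathbb E(1_E\dot\ell^2):\ \mathbb P(E)\le(\alpha''-\alpha)/T\}.$$
Suppose the recursion with budget $\alpha$ ends at level $r_k$. Spend its remaining budget on the hardest paths at that level, and call the resulting information $K^\circ$. Then $K^\circ(r_k)<H(r_k)+\varepsilon$.

Consider any round $l\ge k$ that is completed with budget $\alpha''$. By (A.1) and Step 1,
$$(1-r_l)K_l\le(1-r_l)K^\circ(r_l)+\Delta\le r_k+\varepsilon+\Delta=:\bar r.$$
Since $H(r_l)\le K_l=H(r_{l+1})$, this implies first $r_l\le\bar r$ and then $r_{l+1}\le\bar r$. Therefore $q_\varepsilon(\alpha'')\le q_\varepsilon(\alpha)+\varepsilon+\Delta$. Combining this with Step 4, and letting $\alpha'\downarrow\alpha$ and $\gamma\downarrow0$, gives
$$\liminf_{\varepsilon\downarrow0}q_\varepsilon(\alpha)\ge Q(\alpha+,T).$$

Conversely, the design built by the recursion has $K_\tau(r)\ge K_k=H(r_{k+1})\ge H(r)$ on $[r_k,r_{k+1}]$. Its potential is nondecreasing on $[0,q_\varepsilon(\alpha)]$. So it is feasible, and $q_\varepsilon(\alpha)\le Q(\alpha,T)$. ∎

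### A.6 Proof of Theorem 3

By rotation invariance we may fix $\theta$. Let $X$ be the $N\times d$ covariate matrix, and write $a\approx b$ if $\|a-b\|=o_P(\sqrt d)$. We use Gaussian conditioning (Bolthausen, 2014; Bayati and Montanari, 2011).

Let $e_0,e_1,\dots$ orthonormalize $\theta,m_1,\dots$, and let $l_0,l_1,\dots$ orthonormalize $u_0,u_1,\dots$. Reveal $Xe_0,X^\top l_0,Xe_1,X^\top l_1,\dots$ in this order. Each direction is determined by the previously revealed quantities and independent noise. The unrevealed block of $X$ remains standard normal.

Completing each new vector with finitely many independent normal coordinates gives independent standard normal vectors $G_j\in\mathbb R^N$ and $V_j\in\mathbb R^d$. Each is independent of what precedes it, $G_0=X\theta/\sqrt d$, and
$$Xe_j=G_j+\sum_{i<j}\langle V_i,e_j\rangle l_i+O_P(1),\qquad X^\top l_j=V_j+\sum_{i\le j}\langle G_i,l_j\rangle e_i+O_P(1).\tag{A.12}$$

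Put $K_{-1}=0$ and $b_j=(K_j-K_{j-1})^{1/2}$. Each $b_j$ is positive by (4), and $(1-r_k)(1+K_{k-1})=1$. We prove by induction that
$$m_k\approx(1-r_k)\Big(K_{k-1}\theta+\sum_{j<k}b_jV_j\Big),\qquad\langle u_i,u_j\rangle/d\to K_{i\wedge j}\quad(i,j<k).\tag{A.13}$$
The case $k=0$ is trivial.

Assume (A.13) up to index $k$. Then $\langle m_j,\theta\rangle/d\to r_j$ and $\langle m_i,m_j\rangle/d\to r_{i\wedge j}$ for $i,j\le k$. Also $u_{k-1}\approx\sqrt d\sum_{j<k}b_jl_j$. By (A.12),
$$\frac{Xm_k}{\sqrt d}\approx\sum_{j\le k}\frac{\langle e_j,m_k\rangle}{\sqrt d}G_j+\sum_{j<k}\frac{\langle V_j,m_k\rangle}{\sqrt d}l_j\approx W_k+(1-r_k)u_{k-1},$$
where $W_k$ is the first sum with its coefficients replaced by their limits. The rows of $(W_0,\dots,W_k,G_0)$ are independent copies of $(\omega_{r_0},\dots,\omega_{r_k},\omega_1)$.

For an unretained observation $u_{k-1,i}=0$, so its selection is based on $W_{k,i}$ up to a negligible error. For $k\ge1$ the threshold is hit with probability zero, and for $k=0$ there is no error. The cap at $n$ affects $o_P(d)$ observations. Since $g_{r_k}$ is Lipschitz in $\omega$ and square integrable, $u_k$ is approximated by the vector with entries
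$$1\{\tau_i\le r_k\}\,g_{r_k}(y_i,W_{k,i}),$$
where $\tau_i$ is the design applied to row $i$. The law of large numbers and the martingale property of $g$ give
$$\langle u_j,u_k\rangle/d\to K_j\quad(j\le k),\qquad\langle G_0-W_k,u_k\rangle/d\to(1-r_k)K_k.$$

Using (A.12) again,
$$\frac{X^\top u_k}{\sqrt d}\approx\sum_{j\le k}b_jV_j+\sum_{j\le k}\frac{\langle G_j,u_k\rangle}{\sqrt d}e_j.$$
The first sum has asymptotically the same inner products with $m_1,\dots,m_k$ as $m_k$ does. So $P_k^\perp$ subtracts $m_k$ from it, up to a negligible error.

The second sum lies in the span of $\theta,m_1,\dots,m_k$. Its inner product with $(\theta-m_k)/d$ tends to $(1-r_k)K_k$. Since $P_k^\perp\theta\approx\theta-m_k$ has squared norm $(1-r_k)d+o_P(d)$, the projection of the second sum is approximately $K_k(\theta-m_k)$. Therefore
$$m_{k+1}\approx m_k+(1-r_{k+1})\Big\{K_k\theta+\sum_{j\le k}b_jV_j-(1+K_k)m_k\Big\},$$
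which is (A.13) for $k+1$.

Thus $\|m_k-\theta\|^2/d\to1-r_k$. Projecting the output onto the ball of radius $\sqrt d$ gives the same limit in expectation. The last assertion follows from Theorem 2 and the lower bound of Theorem 1. ∎

### A.7 Proof of Corollary 1

Let
$$I(q)=\int_0^qV_rH'(r)\,dr=\sigma^2H(q)-\log(1-q),\qquad M(r)=T\,\mathbb E[1\{\tau\le r\}\xi_\tau^2/V_\tau].$$
By (5), $M\le K_\tau\le M+\alpha/\sigma^2$.

The design of the recursion has $K_\tau\ge H$ on $[0,q]$, where $q=q_\varepsilon(\alpha)$. Integration by parts gives
$$T\,\mathbb E[1\{\tau<\infty\}\xi_\tau^2]\ \ge\ \int_{[0,q]}V_r\,dM(r)=V_qM(q)+\int_0^qM(r)\,dr\ \ge\ I(q)-O(\alpha).$$
The process $\xi_r$ is continuous and Gaussian with unit variance, so $\mathbb P(\sup_r|\xi_r|>t)\le2e^{-(t-C)^2/2}$ for $t>C$. Since $\mathbb P(\tau<\infty)\le\alpha/T$, the left side is at most $\{2+o(1)\}\alpha\log(T/\alpha)\to u$. Theorem 2 now gives $\limsup I(Q)\le u$.

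Conversely, let $I(q)<u$. Draw an independent level $s\in[0,q]$ with density $V_sH'(s)/I(q)$. Set $\tau=s$ if $|\xi_s|>c$, where $\mathbb P(|\xi|>c)=\alpha/T$, and set $\tau=\infty$ otherwise. Then, on $[0,q]$,
$$M(r)=H(r)\,\frac{T\,\mathbb E[\xi^21\{|\xi|>c\}]}{I(q)},\qquad T\,\mathbb E[\xi^21\{|\xi|>c\}]\to u.$$
Hence $K_\tau\ge H$ on $[0,q]$ for large $T$, so $\tau$ is feasible and $Q\ge q$. We conclude that $I(Q)\to u$, which is the stated equation for $v=1-Q$. ∎
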